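\documentclass[10pt]{article}

\usepackage{amsmath, amssymb, amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{reform}{Problem}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand\R{\mathbb{R}}
\newcommand\Sph{\mathbb{S}^2}
\newcommand\Scal{\mathcal{S}}
\newcommand\Ucal{\mathcal{U}}
\newcommand\Gcal{\mathcal{G}}
\newcommand\Lcal{\mathcal{L}}
\newcommand\Ncal{\mathcal{N}}
\newcommand\pa{\partial}
\newcommand\vt{\vartheta}
\DeclareMathOperator\Div{div}
\DeclareMathOperator\dist{dist}
\DeclareMathOperator\Real{Re}
\DeclareMathOperator\Imag{Im}

\title{On the existence of stationary conical singularities\\ for the Euler equations with surface tension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We show that, in three dimensions, surface tension does not prevent a stationary fluid interface from having points where the curvature and the velocity blow up. For every $N\geq3$ we construct an exact stationary irrotational solution of the two-fluid Euler equations in $\R^3$ whose interface consists of $N$ convex cones with a common vertex. The singularity persists for any value of gravity, and it occurs in flows of finite energy when a smooth pressure is applied away from the vertex.
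\end{abstract}

\section{Introduction}

This paper is concerned with the singularities that a stationary interface between two ideal fluids can have in the presence of surface tension. Let a surface $\Scal$ divide $\R^3$ into open sets $\Omega_1$ and $\Omega_2$, filled with fluids of constant densities $\rho_1\geq0$ and $\rho_2>0$. The velocities $v^j$ and pressures $p^j$ of a stationary irrotational flow obey
\begin{subequations}\label{euler}
\begin{align}
\rho_j(v^j\cdot\nabla)v^j=-\nabla p^j-g\rho_je_2\quad&\text{in }\Omega_j,\label{eulera}\\
\nabla\cdot v^j=0\quad\text{and}\quad\nabla\times v^j=0\quad&\text{in }\Omega_j,\\
v^j\cdot n=0\quad&\text{on }\Scal,\label{eulerc}\\
p^1-p^2=\sigma H\quad&\text{on }\Scal.
\end{align}
\end{subequations}
The constants $\sigma>0$ and $g$ are surface tension and gravity, and $n$ is the outer normal of $\Omega_2$. We write $H$ for the sum of the principal curvatures, taken positive when $\Omega_1$ is convex. The case $\rho_1=0$ is the water waves problem.

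For the evolution problem, Castro--C\'ordoba--Fefferman--Gancedo--G\'omez-Serrano \cite{CCFGG1,CCFGG2} proved that a water wave can touch itself in finite time, with or without surface tension. Such splash singularities also occur in three dimensions \cite{CS1}. With two fluids in the plane they cannot form while the solution stays smooth \cite{FIL,CS2}. Very recently, Carballeira--Castro-L\'opez--Garc\'ia-Ju\'arez--G\'omez-Serrano--Pasquariello \cite{CCGGP} constructed planar self-similar capillary waves that form a corner, with the scaling of Keller and Miksis \cite{KM}. In these solutions the corner is present at a single instant.

Stationary splash singularities were first obtained by C\'ordoba--Enciso--Grubic \cite{CEG1}, who perturbed the planar waves of Crapper with small gravity. They later reached the splash with two fluids in motion \cite{CEG2}. In these solutions each sheet of the interface is regular and the velocity is bounded. The stationary bubbles and drops constructed in three dimensions \cite{MNS,GNS} are smooth, and Craig--Matei \cite{CM} showed that a stationary capillary free surface of class $C^{2,\alpha}$ is analytic (see also \cite{KLM}). Without surface tension the situation is different, as the Stokes corner shows. To our knowledge, no stationary irrotational flow with $\sigma>0$ was known in which the interface loses its local regularity.

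Our goal is to show that such flows exist. By scaling, inertia and surface tension balance on a cone when the velocity is homogeneous of degree $-1/2$. The first result provides infinitely many exact solutions of this kind.

\begin{theorem}\label{T.cone}
Fix $\rho_1\geq0$, $\rho_2>0$ and $\sigma>0$, and let $g=0$. For every integer $N\geq3$ there is a solution of \eqref{euler} with the following properties.
\begin{enumerate}
\item $\Omega_1$ is the union of $N$ open convex cones with smooth cross-sections, whose closures meet only at the origin.
\item $v^1=0$, while $v^2$ is homogeneous of degree $-1/2$ and smooth in $\overline\Omega_2\setminus\{0\}$.
\item For some positive constants $c$ and $C$,
\begin{equation}\label{rates}
c|x|^{-1/2}\leq|v^2|\leq C|x|^{-1/2}\ \text{ in }\overline\Omega_2,\qquad c|x|^{-1}\leq H\leq C|x|^{-1}\ \text{ on }\Scal.
\end{equation}
\item The equations hold in the sense of distributions in all of $\R^3$.
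\end{enumerate}
\end{theorem}

The cones are arranged around the plane $x_3=0$, and the second fluid crosses this plane through the gaps between them. The interface touches itself at one point, as in a splash, but here the curvature and the strength of the vortex sheet are unbounded. The energy is locally finite, and by the last item no source or point force acts at the vertex.

These flows are a hydrodynamic counterpart of the Taylor cone \cite{Taylor}, where surface tension is balanced by an electric field. Taylor's cone is round and explicit. Our problem has no planar or axisymmetric solutions of this form (Remark~\ref{R.none}), so it cannot be reduced to an ordinary differential equation in the same way.

The second theorem shows that the singularity requires neither exact homogeneity nor the absence of gravity.

\begin{theorem}\label{T.finite}
Fix $\rho_1\geq0$, $\rho_2>0$, $\sigma>0$, $g\in\R$ and $N\geq3$. There are constants $U,\delta>0$, a function $p_{\rm ext}\in C_c^\infty(\R^3\setminus\{0\})$ and a solution of \eqref{eulera}--\eqref{eulerc} with
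\[
p^1-p^2+p_{\rm ext}=\sigma H\quad\text{on }\Scal,
\]
which is smooth away from the origin and has the following properties.
\begin{enumerate}
\item $\Omega_1$ consists of $N$ bounded drops whose closures meet only at the origin. Moreover, $v^1=0$ and $v^2-Ue_3\in L^2(\Omega_2)$.
\item Near the origin, \eqref{rates} holds, and $\Omega_1$ is the image of the cones of Theorem~\ref{T.cone} under a map $\Psi$ with $\Psi(0)=0$ and $D\Psi=I+O(|x|^\delta)$.
\end{enumerate}
In particular, the unforced equations \eqref{euler} hold weakly in a neighborhood of the singular point.
\end{theorem}

Equivalently, one can regard the part of $\Scal$ where $p_{\rm ext}\neq0$ as a rigid support that holds the drops in the stream. We do not know whether $p_{\rm ext}$ can be removed, nor whether Theorem~\ref{T.cone} holds for $N=1$ or $2$.

The proof of Theorem~\ref{T.cone} is not perturbative. We look for a domain in the sphere that has $3/4$ as a Neumann eigenvalue and whose boundary curvature is a prescribed quadratic expression in the eigenfunction. We deform this problem into one solved by round discs and apply the Leray--Schauder degree. The main work is to exclude two degenerations that are compatible with the eigenvalue constraint: the cones might swell until the fluid is confined to thin films, or they might flatten into slits. Both are ruled out by a balance of forces.

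Domains in the sphere with many holes also give homogeneous solutions of the one-phase Bernoulli problem, as shown by Hines--Kolesar--McGrath \cite{HKM}. That problem has a Dirichlet condition and no curvature term. Our curvature bound uses an argument of Brezis and Merle \cite{BM}, and the perturbation in Theorem~\ref{T.finite} follows the strategy of Caffarelli--Hardt--Simon \cite{CHS} for minimal cones.

Section~\ref{S.setup} reduces the problem to the sphere. Theorem~\ref{T.cone} is proved in Section~\ref{S.cone} and Theorem~\ref{T.finite} in Section~\ref{S.finite}.

\section{Setting up the problem}\label{S.setup}

\subsection{The potential formulation}

We take the first fluid at rest and set, for a constant $b$,
\[
v^2=\sqrt{2\sigma/\rho_2}\,\nabla\phi,\qquad p^2=-\sigma|\nabla\phi|^2-g\rho_2x_2,\qquad p^1=\sigma b-g\rho_1x_2 .
\]
With $\gamma:=g(\rho_2-\rho_1)/\sigma$, the system \eqref{euler} becomes the following.

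\begin{reform}\label{P.pot}
Find $\Omega_2$ and $\phi$ such that
\[
\Delta\phi=0\ \text{ in }\Omega_2,\qquad \pa_n\phi=0\ \text{ and }\ H=|\nabla\phi|^2+b+\gamma x_2\ \text{ on }\Scal.
\]
\end{reform}

Let $\rho,v,p$ equal $\rho_j,v^j,p^j$ in $\Omega_j$. The distributional form of \eqref{euler} is $\Div v=\Div(\rho v)=0$ together with
\begin{equation}\label{weak}
\int_{\R^3}\big[(\rho\,v\otimes v+pI):\nabla\xi-g\rho\,\xi_2\big]\,dx=\sigma\int_\Scal\Div_\Scal\xi\qquad\text{for }\xi\in C_c^\infty(\R^3,\R^3).
\end{equation}
Our solutions will be classical away from the origin, so these identities hold for test functions vanishing near it. They will also satisfy $|v|^2+|p|\leq C/|x|$ near the origin and $\operatorname{area}(\Scal\cap B_r)\leq Cr^2$. Cutting off a general test function at scale $\epsilon$ then produces errors $O(\epsilon)$. Hence the equations hold weakly across the origin.

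\subsection{Reduction to the sphere}

Let $b=\gamma=0$, let $\Omega_2$ be the cone over a smooth domain $\omega\subset\Sph$, and put $\phi=r^{1/2}f(x/r)$ with $r=|x|$. Then $H=\kappa/r$, where $\kappa$ is the geodesic curvature of $\pa\omega$, positive when the holes of $\omega$ are convex. From now until Section~\ref{S.finite}, differential operators are those of the sphere.

\begin{reform}\label{P.sphere}
Find $\omega\subset\Sph$ and $f\not\equiv0$ such that
\[
\Delta f+\tfrac34f=0\ \text{ in }\omega,\qquad \pa_nf=0\ \text{ and }\ \kappa=|\nabla f|^2+\tfrac14f^2\ \text{ on }\pa\omega.
\]
\end{reform}

We use longitude $\vt$ and latitude $\beta$, so that $x=(\cos\beta\cos\vt,\cos\beta\sin\vt,\sin\beta)$.

\begin{remark}\label{R.none}
Problem~\ref{P.sphere} has no axisymmetric solutions. If $f=f(\beta)$ were one, then $f'(\beta)\cos\vt$ would be a Dirichlet eigenfunction of $\omega$ with zero mean and eigenvalue $3/4$. This is impossible because the first nonzero eigenvalue of $\Sph$ is $2$. In the plane, the sides of a wedge have no curvature, so the velocity would vanish on them and hence everywhere.
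\end{remark}

\subsection{Choice of parametrization}

Fix $N\geq3$. Let $R$ be the rotation of angle $2\pi/N$ about the $x_3$-axis and let
\[
L:=\{|\vt|<\pi/N,\ |\beta|<\pi/2\}
\]
be the open lune centered at $e_1$. Let $X$ be the space of even $\pi$-periodic functions of class $C^{2,1/2}$, and consider its open subset
\[
\Ucal:=\{u\in X:\ u(\alpha)>\cot(\pi/N)\,|\cos\alpha|\ \text{ for all }\alpha\}.
\]
For $u\in\Ucal$ we define
\[
K_u:=\{\cos d\,e_1+\sin d\,(\cos\alpha\,e_2+\sin\alpha\,e_3):\ 0\leq d\leq\operatorname{arccot}u(\alpha)\},\qquad \omega_u:=\Sph\setminus\bigcup_{j=1}^NR^jK_u.
\]
The set $K_u$ is a compact subset of $L$, symmetric under $x_2\mapsto-x_2$ and $x_3\mapsto-x_3$. Its boundary is the radial projection of the curve $(u,\cos\alpha,\sin\alpha)$, and has geodesic curvature
\begin{equation}\label{kappa}
\kappa_u=\frac{u''+u}{G(u)},\qquad G(u):=\Big(1+\frac{u'^2}{1+u^2}\Big)^{3/2}.
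\end{equation}

Let $\lambda(u)$ be the lowest Neumann eigenvalue of $\omega_u$ among functions that are odd in $x_3$. Since $K_u$ is star-shaped, $\omega_u\cap\{x_3>0\}$ is connected. Hence this eigenvalue is simple in the odd class, and it has a unique eigenfunction $f_u$ with
\[
f_u>0\ \text{ for }x_3>0,\qquad \|f_u\|_{L^2(\omega_u)}=1 .
\]
By uniqueness, $f_u$ is invariant under $R$ and even in $x_2$. We denote by $Q_u$ the restriction of $|\nabla f_u|^2+\frac14f_u^2$ to $\pa K_u$, viewed as a function of $\alpha$. Pulling back to a fixed domain and using Schauder estimates and the simplicity of the eigenvalue, one sees that $u\mapsto(\lambda(u),Q_u)$ is continuous from $\Ucal$ to $\R\times C^{1,1/2}$.

\begin{reform}\label{P.tau}
Given $\tau\in[0,1]$, find $u\in\Ucal$ and $\Lambda\in\R$ such that
\[
\kappa_u=\Lambda\big((1-\tau)Q_u+\tau\big),\qquad\lambda(u)=\tfrac34 .
\]
\end{reform}

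Since $u''+u$ has positive mean, every solution has $\Lambda>0$. Thus $\kappa_u\geq0$ and $K_u$ is convex. When $\tau=0$, the pair $(\omega_u,\sqrt\Lambda f_u)$ solves Problem~\ref{P.sphere}.

\subsection{Sequences of convex holes}\label{S.seq}

Let $u_n\in\Ucal$ be such that the sets $K_n:=K_{u_n}$ are convex. Throughout, $c$ and $C$ denote positive constants independent of $n$, and we pass to subsequences without comment. We may assume that $K_n$ converges to a set $K\subset\overline L$ in the Hausdorff distance. The set $K_n$ meets the equator in an arc $|\vt|\leq a_n$, and we may assume that $a_n\to a\in[0,\pi/N]$.

In the coordinates $(x_2/x_1,x_3/x_1)=(\tan\vt,\tan\beta/\cos\vt)$, the set $K_n$ is a planar convex set symmetric about both axes. Therefore a point of $K_n$ stays in $K_n$ when $|\vt|$ or $|\beta|$ is decreased. In particular $K_n\subset\{|\vt|\leq a_n\}$, and the fundamental domain
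\[
D_n:=\omega_{u_n}\cap\{0<\vt<\pi/N,\ 0<\beta<\pi/2\}
\]
has the form $\{\pi/N-w_n(\beta)<\vt<\pi/N\}$ with $w_n$ nondecreasing.

If $K$ contains a pole, the convex cone over $K$ contains the $x_3$-axis, and so $K$ is the closed lune $\{|\vt|\leq a\}$. By convexity, every interior point of $K$ lies in $K_n$ for large $n$. We will use the function
\[
\Theta(\beta):=\int_0^\beta\frac{ds}{\cos s}\leq\log\frac2{\cos\beta}.
\]

\begin{lemma}\label{L.eig}
If $a=\pi/N$ and $K\neq\overline L$, then $\lambda(u_n)\to0$. If $a=0$, or if $a<\pi/N$ and $K$ contains a pole, then $\liminf\lambda(u_n)\geq2$.
\end{lemma}

\begin{proof}
In the first case, $\omega_{u_n}$ meets the equator in $N$ arcs that shrink to points. Let $\eta_n$ be a logarithmic cutoff, even in $x_3$, that vanishes near these arcs and tends to $1$ in $H^1(\Sph)$. The test function $\eta_n\operatorname{sign}x_3$ has Dirichlet integral tending to zero. Its squared $L^2$ norm tends to $N(|L|-|K|)>0$, so $\lambda(u_n)\to0$.

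For the second statement, write $\lambda=\lambda(u_n)$ and normalize the eigenfunction so that $\int_{D_n}f^2=1$ and $\int_{D_n}|\nabla f|^2=\lambda$. Let $J=(a_n,\pi/N)$, whose length is bounded below. The meridians with $\vt\in J$ miss the holes, and $f$ vanishes on the equator. On each of them,
\[
2\int_0^{\pi/2}f^2\cos\beta\,d\beta\leq\int_0^{\pi/2}f_\beta^2\cos\beta\,d\beta,\qquad f(\vt,\beta)^2\leq\Theta(\beta)\int_0^{\pi/2}f_\beta(\vt,s)^2\cos s\,ds .
\]
The first inequality shows that the part of $D_n$ with $\vt\in J$ carries mass at most $\lambda/2$.

Let $E$ be the rest of $D_n$ and let $\ell_n(\beta)$ be the angular length of its section at latitude $\beta$. This function is nondecreasing, and under our hypotheses it tends to zero for each $\beta<\pi/2$. At a point of $E$ we have
\[
f^2\leq\frac2{|J|}\int_Jf^2\,d\vt+\frac{2\pi}N\int f_\vt^2\,d\vt ,
\]
the last integral being over the section of $D_n$ at the same latitude. Since $f_\vt^2\leq\cos^2\!\beta\,|\nabla f|^2$, it follows that
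\[
\int_Ef^2\leq C\lambda\Big(\int_0^{\pi/2}\ell_n\Theta\cos\beta\,d\beta+\sup_\beta\,\ell_n\cos^2\beta\Big)=o(1)\,\lambda .
\]
Hence $1\leq(\frac12+o(1))\lambda$.
\end{proof}

\section{Proof of Theorem~\ref{T.cone}}\label{S.cone}

The theorem will follow by a degree argument from the following a priori estimate.

\begin{proposition}\label{P.compact}
The set of solutions $(u,\Lambda,\tau)$ of Problem~\ref{P.tau} is a compact subset of $\Ucal\times\R\times[0,1]$.
\end{proposition}

To prove it, we take a sequence of solutions and use the notation of Section~\ref{S.seq}, often omitting the index $n$. We write $\Gamma=\pa K_n$ and
\[
\kappa=AQ+B,\qquad A:=\Lambda(1-\tau)\geq0,\qquad B:=\Lambda\tau\geq0 .
\]
Let $x(s)$ be an arc-length parametrization of $\Gamma$, and let $m=(m_1,m_2,m_3)$ be the unit normal that is tangent to $\Sph$ and points out of $K_n$. Then
\begin{equation}\label{frenet}
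x''+x=-\kappa m,\qquad m'=\kappa x' .
\end{equation}
By convexity, $\Gamma$ has length at most $2\pi$, and $y\cdot m\leq0$ for all $y\in K_n$. Taking $y=e_1$, and then the mirror image of $x$ in the equator, we find $m_1\leq0$ and $x_3m_3\geq0$. The Gauss--Bonnet theorem and \eqref{frenet} give
\begin{equation}\label{total}
\int_\Gamma\kappa\,ds\leq2\pi,\qquad\int_\Gamma\kappa\,|m_1|\,ds=\int_\Gamma x_1\,ds .
\end{equation}
The second integral measures the pull of surface tension on the hole. The next lemma bounds the force with which the flow can oppose it.

\begin{lemma}\label{L.rellich}
If $\chi:\Sph\to[0,1]$ is Lipschitz and vanishes outside $L$, then
\[
\int_\Gamma\chi\,Q\,|m_1|\,ds\leq C\big(1+\|\nabla\chi\|_{L^\infty}\big).
\]
\end{lemma}

\begin{proof}
Let $V=-\chi\nabla x_1$, so that $V\cdot m=\chi|m_1|$ on $\Gamma$. Writing $Q=|\nabla f|^2+\frac14f^2$ in all of $\omega_u$, the equation $\Delta f=-\frac34f$ yields the Rellich identity
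\[
\Div\big(QV-2(V\cdot\nabla f)\nabla f\big)=Q\Div V-2\,\nabla_{\nabla f}V\cdot\nabla f+2f\,V\cdot\nabla f .
\]
Integrate over $\omega_u$, using the Neumann condition and $\|f\|_{H^1}^2=7/4$.
\end{proof}

We first show that the fluid cannot be squeezed into thin films. The reason is that the curvature would have to concentrate at the poles, where the flow is too weak to sustain it. This is where we need $N\geq3$, since for $N=2$ the lune has no corners.

\begin{lemma}\label{L.film}
$K\neq\overline L$.
\end{lemma}

\begin{proof}
Suppose that $K=\overline L$. Then $w_n(\beta)\to0$ for each $\beta<\pi/2$, and therefore
\[
w:=w_n(\pi/4)\to0,\qquad W:=\sup_\beta\,w_n(\beta)\cos\beta\to0 .
\]
For $0\leq\beta\leq\pi/4$, let $f_\Gamma(\beta)$ be the value of $f$ at the point of $\Gamma$ with latitude $\beta$ and $\vt>0$. Set
\[
S:=\int_0^{\pi/4}f_\Gamma^2\,d\beta .
\]

\emph{Step 1: $S\to\infty$.} Assume that $S$ is bounded along a subsequence. Let $D'$ and $D''$ be the parts of $D_n$ below and above latitude $\pi/4$. Integrating along parallels from $\Gamma$ we obtain
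\begin{equation}\label{lower}
\int_{D'}f^2\leq2wS+2w^2\int_{D'}|\nabla f|^2\leq Cw .
\end{equation}
As $|D'|\leq Cw$, this gives $\int_{D'}f\leq Cw$.

Let $\eta(\beta)$ be smooth and nondecreasing, with $\eta=0$ for $\beta\leq\pi/8$ and $\eta=1$ for $\beta\geq\pi/4$. Since $m_3\geq0$ on the upper half of $\Gamma$, we have $\pa_n\eta\leq0$ on $\pa D_n$. Hence
\begin{equation}\label{L1}
\frac34\int_{D''}f\leq\int_{D_n}\nabla f\cdot\nabla\eta\leq-\int_{D_n}f\,\Delta\eta\leq C\int_{D'}f\leq Cw .
\end{equation}

For $\beta>\pi/4$, let $\bar f(\beta)$ be the mean of $f$ over $\pi/N-w<\vt<\pi/N$. By \eqref{L1}, $\bar f\leq C$ at some point of $(\pi/4,\pi/3)$. Moreover $\int\bar f'^2\cos\beta\,d\beta\leq1/w$, so
\[
0\leq\bar f(\beta)\leq C\big(\Theta(\beta)/w\big)^{1/2}.
\]
The Poincar\'e inequality on parallels gives $\|f-\bar f\|_{L^2(D'')}\leq W$. Write $f^2=f(f-\bar f)+f\bar f$, and split the last term according to whether $\cos\beta\geq w$. Then
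\[
\int_{D''}f^2\leq W+\Big(\sup_{\cos\beta\geq w}\bar f\Big)\int_{D''}f+\|\bar f\|_{L^2(D''\cap\{\cos\beta<w\})}\leq W+C\Big(w\log\frac2w\Big)^{1/2}\to0 .
\]
Together with \eqref{lower}, this contradicts $\int_{D_n}f^2=1/(4N)$.

\emph{Step 2: the curvature concentrates at the poles.} In the planar coordinates of Section~\ref{S.seq}, the right side of $K_n$ is the graph of a concave function that converges locally uniformly to the constant $\tan(\pi/N)$. Its derivative therefore tends to zero locally uniformly, and
\begin{equation}\label{sides}
\int_{\Gamma\cap\{|\beta|\leq\pi/3\}}\kappa\,ds\to0 .
\end{equation}
This part of $\Gamma$ has length at least $4\pi/3$, and $x_1\geq\frac12\cos\frac\pi N\geq\frac14$ on it. By \eqref{total} and \eqref{sides}, for large $n$ we have
\begin{equation}\label{poles}
\int_{\Gamma\cap\{|\beta|\geq\pi/3\}}\kappa\,|m_1|\,ds\geq1 .
\end{equation}

\emph{Step 3: separation from $\pa L$.} Let $P$ be the point of $\Gamma$ with latitude $\pi/4$ and longitude $\vt_P>0$, and let $\mu:=m_3(P)$. Since $m_3$ vanishes on the equator, \eqref{frenet} gives
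\begin{equation}\label{mu}
\mu=\int_0^{\pi/4}\kappa\cos\beta\,d\beta\geq c\,(AS+B)>0 ,
\end{equation}
and $\mu\to0$ by \eqref{sides}.

Take $y\in K_n$ with $\vt\geq0$ and $\beta\geq\pi/3$, so that $\vt\leq\vt_P$. The relations $y\cdot m(P)\leq0=P\cdot m(P)$ read
\[
m_1\cos\vt+m_2\sin\vt+\mu\tan\beta\leq0=m_1\cos\vt_P+m_2\sin\vt_P+\mu ,
\]
with $m_1$ and $m_2$ evaluated at $P$. It follows that $\vt_P-\vt\geq\mu(\tan\beta-1)$. Consequently
\[
\dist(y,\Sph\setminus L)\geq\cos\beta\,\sin\Big(\frac\pi N-\vt\Big)\geq\frac2\pi\,\mu\,(\sin\beta-\cos\beta)\geq\frac\mu5 .
\]
By symmetry, this bound holds at all points of $K_n$ with $|\beta|\geq\pi/3$.

Now apply Lemma~\ref{L.rellich} with $\chi=\min\{1,5\mu^{-1}\dist(\cdot,\Sph\setminus L)\}$. By \eqref{poles}, \eqref{mu} and Step~1,
\[
1\leq\int_\Gamma\chi\,(AQ+B)\,|m_1|\,ds\leq\frac{CA}\mu+CB\leq\frac CS+C\mu\to0 .
\]
This contradiction proves the lemma.
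\end{proof}

Since $\lambda(u_n)=3/4$, Lemmas~\ref{L.eig} and~\ref{L.film} imply that $0<a<\pi/N$ and that $K$ contains no pole. Thus $K$ is a compact subset of $L$ that contains an arc of the equator. The length of $\Gamma$ is then bounded below, and \eqref{total} gives
\begin{equation}\label{Bbound}
B\leq C,\qquad\int_\Gamma\kappa\,|m_1|\,ds\geq c .
\end{equation}

It remains to exclude slits and to bound the curvature. For this we use the stereographic coordinate $z=(x_2+ix_3)/(1+x_1)$, in which $ds=\varpi\,|dz|$ with $\varpi=2/(1+|z|^2)$. The Euclidean curvature of $\Gamma$ is $k=\varpi(\kappa+z\cdot\hat m)$, where $\hat m$ is the Euclidean outer normal. This is positive, so $K_n$ is also convex in the $z$-plane.

Let $\Phi_n(\zeta)=c_n\zeta+O(1/\zeta)$, with $c_n>0$, be the conformal map from $\{|\zeta|>1\}$ onto the exterior of $K_n$. It is odd and commutes with complex conjugation. By the Kellogg--Warschawski theorem it is $C^2$ up to the boundary, with nonvanishing derivative. The capacity $c_n$ is comparable to the diameter of $K_n$, so we may assume that $c_n\to c_\infty>0$.

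The function $q_n(t):=k\,|\Phi_n'(e^{it})|$ is the derivative of the tangent angle. It is positive and $\pi$-periodic, and has integral $2\pi$. Since $1+\Real(\zeta\Phi_n''/\Phi_n')=q_n$ on the unit circle, we have
\begin{equation}\label{SC}
\log|\Phi_n'(\zeta)|=\log c_n+\frac1\pi\int_0^{2\pi}\log\big|1-e^{is}/\zeta\big|\,q_n(s)\,ds\qquad\text{for }|\zeta|\geq1.
\end{equation}
In particular $|\Phi_n'|\leq4c_n$. We may assume that $q_n\,dt$ converges weakly to a measure $q_\infty$. The maps $\Phi_n$ converge locally uniformly to the exterior conformal map $\Phi$ of $K$.

Set $F_n:=f\circ\Phi_n$. On the unit circle,
\begin{equation}\label{Qconf}
Q=\frac{(\pa_tF_n)^2}{\varpi^2|\Phi_n'|^2}+\frac{F_n^2}4,\qquad
q_n=\frac{A\,(\pa_tF_n)^2}{\varpi\,|\Phi_n'|}+\varpi\,|\Phi_n'|\Big(\frac A4F_n^2+B+z\cdot\hat m\Big).
\end{equation}

\begin{lemma}\label{L.F}
The functions $F_n(e^{it})$ are bounded in $C^{1,3/4}$. There is $t_1>0$ such that $|\pa_tF_n|\geq c$ for $|t|\leq t_1$ and large $n$.
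\end{lemma}

\begin{proof}
Since $|\Phi_n'|\leq C$ and $K$ is compact in $L$, a fixed annulus $\{1<|\zeta|<1+2d\}$ is mapped into $L\setminus K_n$. There
\[
\Delta_\zeta F_n+\tfrac34\varpi^2|\Phi_n'|^2F_n=0 ,
\]
with the Neumann condition on the unit circle. The Dirichlet integral of $F_n$ is bounded by conformal invariance. Its mean over the annulus is zero because it is odd in $\Imag\zeta$, so $F_n$ is bounded in $H^1$.

After even reflection in the unit circle, $F_n$ solves an equation of the same form with a bounded nonnegative potential. It is therefore bounded in $W^{2,p}$ on $\{(1+d)^{-1}\leq|\zeta|\leq1+d\}$ for every $p<\infty$. This proves the first claim, and shows that $F_n$ converges in $C^1$ to a function $F$.

We claim that $F\not\equiv0$. By interior estimates, the eigenfunctions converge locally uniformly in the connected set $\Sph\setminus\bigcup_jR^jK$ to an analytic function. If $F\equiv0$, this limit vanishes on an open set and hence everywhere. The eigenfunctions then tend to zero uniformly, both near the holes and away from them, which contradicts their normalization.

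In the upper half of the two-sided annulus, $F$ is nonnegative and superharmonic, and it vanishes on the real axis. By Hopf's lemma, $\pa_tF>0$ at $\zeta=1$. The second claim now follows from the $C^1$ convergence.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P.compact}]
By \eqref{total}, \eqref{Qconf} and Lemma~\ref{L.F},
\begin{equation}\label{key}
2\pi\geq A\int_\Gamma Q\,ds\geq cA\int_{-t_1}^{t_1}\frac{dt}{|\Phi_n'(e^{it})|}.
\end{equation}
Since $|\Phi_n'|\leq C$, it follows that $A$ and $\Lambda=A+B$ are bounded.

We next show that every atom of $q_\infty$ has mass less than $\pi$. Otherwise, periodicity forces $q_\infty=\pi(\delta_{t_0}+\delta_{t_0+\pi})$. Then \eqref{SC} gives $\Phi=c_\infty(\zeta+e^{2it_0}/\zeta)$, so $K$ is a segment. As $K$ contains an arc of the equator, we can take $t_0=0$.

In this situation the area of $K_n$ tends to zero, so
\[
\int_\Gamma|m_1|\,ds=-\int_{K_n}\Delta x_1=2\int_{K_n}x_1\to0 .
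\]
Apply Lemma~\ref{L.rellich} with a fixed cutoff equal to $1$ near $K$. By \eqref{Bbound}, we get $c\leq CA+o(1)$, so $A$ is bounded below. On the other hand, the kernel in \eqref{SC} is upper semicontinuous and bounded above, whence
\[
\limsup_{n\to\infty}|\Phi_n'(e^{it})|\leq2c_\infty|\sin t| .
\]
By Fatou's lemma the right side of \eqref{key} tends to infinity, which is absurd.

Therefore there are $\epsilon,d>0$ such that, for large $n$, every arc of length $2d$ has $q_n$-mass at most $(1-\epsilon)\pi$. Let $I$ be an arc of length $d$, let $2I$ be the concentric arc of twice the length, and put $M=\int_{2I}q_n$. For $t\in I$, formula \eqref{SC} and Jensen's inequality give
\[
|\Phi_n'(e^{it})|^{-p}\leq C\int_{2I}\Big(\frac2{|e^{it}-e^{is}|}\Big)^{pM/\pi}\frac{q_n(s)}M\,ds .
\]
Choosing $p>1$ with $p(1-\epsilon)<1$, we conclude that $1/|\Phi_n'|$ is bounded in $L^p$ of the circle. By \eqref{Qconf}, so is $q_n$.

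Up to sign, $\pa_t\log|\Phi_n'|$ is the Hilbert transform of $q_n$. Hence $\log|\Phi_n'|$ is bounded in $W^{1,p}\subset L^\infty$. Then \eqref{Qconf} shows that $q_n$ is bounded in $L^\infty$, so $\log|\Phi_n'|$ is bounded in $W^{1,4}\subset C^{3/4}$. It follows that $\kappa=AQ+B$ is bounded in $C^{3/4}$ as a function of arc length.

A symmetric convex set with bounded curvature contains a fixed disc about its center, so $u_n\leq C$. Since $u_n''+u_n\geq0$, also $|u_n'|\leq C$. By \eqref{kappa}, $u_n$ is bounded in $C^{2,3/4}$, and a subsequence converges in $X$. The limit lies in $\Ucal$ because $K\subset L$, and it solves Problem~\ref{P.tau} by continuity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T.cone}]
The operator $\pa_\alpha^2+1$ is invertible on $\pi$-periodic functions. The solutions of Problem~\ref{P.tau} are thus the fixed points of
\[
T_\tau(u,\Lambda):=\Big((\pa_\alpha^2+1)^{-1}\big[\Lambda\big((1-\tau)Q_u+\tau\big)G(u)\big],\ \Lambda-\lambda(u)+\tfrac34\Big).
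\]
This map is continuous from $\Ucal\times\R\times[0,1]$ into $C^{3,1/2}\times\R$, so it is locally compact as a map into $X\times\R$. By Proposition~\ref{P.compact}, all the fixed points lie in a bounded open set $O$, with $\overline O\subset\Ucal\times\R$, on whose closure $T_\tau$ is a compact homotopy. Hence the Leray--Schauder degree $\deg(I-T_\tau,O,0)$ does not depend on $\tau$.

We compute it at $\tau=1$. Then $\pa K_u$ is a circle, centered at $e_1$ by symmetry, so $u\equiv\Lambda>\cot(\pi/N)$. Let $\lambda_0(\Lambda)$ be the value of $\lambda$ at this constant function. By Lemma~\ref{L.eig}, $\lambda_0\to0$ as $\Lambda\downarrow\cot(\pi/N)$, and $\liminf\lambda_0\geq2$ as $\Lambda\to\infty$. Choose an interval $(\Lambda_-,\Lambda_+)$ that contains all solutions of $\lambda_0=3/4$ and satisfies
\[
\lambda_0(\Lambda_-)<\tfrac34<\lambda_0(\Lambda_+).
\]
By excision we may replace $O$ by $O':=\{\Lambda_-<\Lambda<\Lambda_+,\ \|u-\Lambda\|_X<\epsilon\}$ with $\epsilon$ small. For $s\in[0,1]$ consider the maps
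\[
(u,\Lambda)\mapsto\Big(\Lambda+s\Lambda(\pa_\alpha^2+1)^{-1}[G(u)-1],\ \Lambda-s\lambda(u)-(1-s)\lambda_0(\Lambda)+\tfrac34\Big),
\]
which agree with $T_1$ at $s=1$. A fixed point in $\overline{O'}$ satisfies $\|u-\Lambda\|_X\leq C\|u-\Lambda\|_X^2$. So $u\equiv\Lambda$ and $\lambda_0(\Lambda)=3/4$, and the point is not on $\pa O'$. The degree is therefore that of $(u,\Lambda)\mapsto(u-\Lambda,\lambda_0(\Lambda)-\frac34)$, which is $1$.

It follows that $T_0$ has a fixed point, which yields a solution $(\omega,f)$ of Problem~\ref{P.sphere} with $N$ convex holes. If $u\in C^{k,1/2}$ with $k\geq2$, then $Q_u\in C^{k-1,1/2}$ and so $u\in C^{k+1,1/2}$. Hence $\pa\omega$ and $f$ are smooth.

Finally, $|\nabla f|^2+\frac14f^2$ is positive on $\overline\omega$. Indeed, $f\neq0$ off the equator by the maximum principle and Hopf's lemma. On the equator $\nabla f\neq0$, by Hopf's lemma at interior points and by Lemma~\ref{L.F}, applied to a constant sequence, at boundary points. This gives \eqref{rates}. The last assertion of the theorem was checked after \eqref{weak}.
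\end{proof}

\section{Proof of Theorem~\ref{T.finite}}\label{S.finite}

Let $(\omega,f)$ be the solution of Problem~\ref{P.sphere} just constructed, and fix any $b\in\R$. In this section, ``even'' and ``odd'' refer to the reflection $x_3\mapsto-x_3$, which is compatible with gravity. Write the odd Neumann eigenvalues of $\omega$ as $\nu_j(\nu_j+1)$ with $\nu_j>0$, and let $f_j$ be the eigenfunctions, with $f_1=f$. Since the first one is simple,
\begin{equation}\label{gap}
\tfrac12=\nu_1<\nu_2\leq\nu_3\leq\cdots
\end{equation}
Thanks to this gap, the only parameter we will have to adjust is the speed of the stream.

We use the coordinates $x=e^ty$, with $y\in\Sph$, and the weighted spaces $H^s_\delta:=e^{\delta t}H^s$. Set
\begin{align*}
X_\delta&:=H^4_{\delta,\rm even}(\R\times\pa\omega)\times H^4_{\delta,\rm odd}(\R\times\omega),\\
Y_\delta&:=H^2_{\delta,\rm odd}(\R\times\omega)\times H^{5/2}_{\delta,\rm odd}(\R\times\pa\omega)\times H^2_{\delta,\rm even}(\R\times\pa\omega).
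\end{align*}
Extend the normal $m=-n$ of $\pa\omega$ to a smooth symmetric vector field on $\Sph$ supported in a thin collar, and let $\Pi$ be the projection of the collar onto $\pa\omega$. A small function $h$ on $\R\times\pa\omega$ defines a deformation
\[
\Psi_h(e^ty):=e^t\exp_y\big(h(t,\Pi y)\,m(y)\big).
\]
On the deformed cone, define $\phi$ by $\phi\circ\Psi_h=r^{1/2}(f+\psi)$, and let
\[
\Gcal(h,\psi):=\big(r^{3/2}\Delta\phi,\ r^{1/2}\pa_n\phi,\ r(H-|\nabla\phi|^2)\big)\circ\Psi_h .
\]
This is a nonlinear differential operator with coefficients independent of $t$, and $\Gcal(0,0)=0$. Let $\Lcal=(\Lcal_1,\Lcal_2,\Lcal_3)$ be its linearization at zero.

The remainder $\Gcal-\Lcal$ vanishes to second order, and the Sobolev spaces that appear in $Y_\delta$ are algebras. So for $\delta>0$, after restriction to $t\leq0$,
\begin{equation}\label{quad}
\Gcal-\Lcal\ \text{ is Lipschitz from a small ball of }X_\delta\text{ into }Y_{2\delta}.
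\end{equation}

\begin{lemma}\label{L.iso}
The operator $\Lcal:X_\delta\to Y_\delta$ is an isomorphism for all but finitely many $\delta\in(0,1)$.
\end{lemma}

\begin{proof}
Replace $\pa_t$ by a complex number $z$. This gives a polynomial family of operators
\[
\Lcal(z):H^4(\pa\omega)\times H^4(\omega)\to H^2(\omega)\times H^{5/2}(\pa\omega)\times H^2(\pa\omega),
\]
acting on functions with the stated parities. Give each $H^s$ the norm $\|\cdot\|_{H^s}+|z|^s\|\cdot\|_{L^2}$. By Plancherel's theorem, it suffices to bound $\Lcal(z)^{-1}$ uniformly on the line $\Real z=\delta$.

The principal part of $\Lcal(z)$ is triangular:
\[
(h,\psi)\mapsto\big((\Delta_\omega+z^2)\psi+P_2h,\ \ \pa_n\psi+P_1h,\ \ -(\pa_s^2+z^2)h\big),
\]
where $P_j$ has order $j$ in $(\pa_s,z)$. Let $0\leq\Real z\leq1$ and let $|z|$ be large. Then $\pa_s^2+z^2$ and the Neumann problem for $\Delta_\omega+z^2$ are invertible in these norms, uniformly in $z$ \cite{AV}. Solving first for $h$ and then for $\psi$, we see that the principal part has a uniformly bounded inverse.

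The remaining terms have norm $O(|z|^{-1/2})$. The largest is the boundary trace of the first derivatives of $\psi$, in the third component. Hence $\Lcal(z)$ has a uniformly bounded inverse for such $z$.

Any two members of the family differ by a compact operator. By the analytic Fredholm theorem, $\Lcal(z)$ is then invertible at all but finitely many points of the strip.
\end{proof}

We fix $\delta>0$ as in Lemma~\ref{L.iso} with $2\delta<\min\{1,\nu_2-\frac12\}$. Truncate and round off the $N$ cones outside $B_2$, keeping the reflection symmetry. This gives $N$ compact convex bodies that are smooth away from the origin and meet only there. Let $\Omega^0$ be their exterior.

We call a pair $F=(F_1,F_2)$ of odd functions on $\Omega^0$ and $\pa\Omega^0$ \emph{admissible} if it is supported in $\overline B_1$ and
\[
(r^{3/2}F_1,\ r^{1/2}F_2)\in H^2_{2\delta}\times H^{5/2}_{2\delta}.
\]
Admissible pairs form a Banach space with the corresponding norm.

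\begin{lemma}\label{L.ext}
There are $U_0>0$ and an odd harmonic function $\phi_0$ in $\Omega^0$ such that
\[
\pa_n\phi_0=0,\qquad\nabla\phi_0-U_0e_3\in L^2,\qquad r^{-1/2}\phi_0-f\in H^4_{2\delta}(t\leq0).
\]
Furthermore, there is a linear map that assigns to each admissible $F$ an odd function $\theta_F$ and a number $U_F$ with
\[
(\Delta\theta_F,\pa_n\theta_F)=F,\qquad\nabla\theta_F-U_Fe_3\in L^2,\qquad|U_F|+\|r^{-1/2}\theta_F\|_{H^4_{2\delta}(t\leq0)}\leq C\|F\| .
\]
\end{lemma}

\begin{proof}
Consider an odd harmonic function of finite energy in $\Omega^0\cap B_{3/2}$ that satisfies the Neumann condition on the cones. By separation of variables it equals $\sum_jd_jr^{\nu_j}f_j$. By \eqref{gap} and the choice of $\delta$, it differs from $d_1r^{1/2}f$ by an element of $r^{1/2}H^4_{2\delta}(t\leq0)$.

The Lax--Milgram lemma, in the space of odd functions with square integrable gradient, gives $\psi_0$ such that $x_3+\psi_0$ is harmonic and satisfies the Neumann condition. At infinity $\psi_0=O(|x_3|/|x|^3)$. So the negative part of $x_3+\psi_0$ in $\{x_3>0\}$ has bounded support, and testing the equation with its odd extension shows that it vanishes. Pairing $x_3+\psi_0$ with $f$ on a small sphere now gives $d_1>0$. We take $\phi_0=(x_3+\psi_0)/d_1$.

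Given $F$, we first solve the Neumann problem on the whole cone in $r^{1/2}H^4_{2\delta}$, by the Fourier transform in $t$. This is possible because, on odd functions, the Neumann problem for $\Delta_\omega+(z+\frac12)(z+\frac32)$ fails to be invertible only at $z=\nu_j-\frac12$ and $z=-\nu_j-\frac32$. Next we cut off the solution between $r=3/2$ and $r=2$, and remove the error with the Lax--Milgram lemma. The correction is harmonic in $\Omega^0\cap B_{3/2}$ and satisfies the Neumann condition there. Subtracting a multiple of $\phi_0$ cancels its coefficient $d_1$ and gives $\theta_F$. Each step is linear and bounded.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T.finite}]
The unknown is a function $e$ in the closed ball of small radius $\epsilon$ in $H^2_{\delta,\rm even}(\R\times\pa\omega)$. Let $\chi(t)$ be a smooth cutoff with values in $[0,1]$, equal to $1$ for $t\leq-1$ and to $0$ for $t\geq-1/2$. Set
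\[
(h,\psi):=\Lcal^{-1}(0,0,e),\qquad\Psi:=\Psi_{\chi h},\qquad\Omega_2:=\Psi(\Omega^0),\qquad\phi_1:=\phi_0+\chi\,r^{1/2}\psi .
\]

We begin by constructing the exact potential flow in $\Omega_2$. Let $\Ncal_e$ be the pullback of $(\Delta,\pa_n)$ under $\Psi$. The pair $\Ncal_e\phi_1$ is admissible and has norm $O(\epsilon)$. Indeed, for $t\leq-1$ the linear terms cancel because $\Lcal_1(h,\psi)=0$ and $\Lcal_2(h,\psi)=0$. What is left is the remainder in \eqref{quad} and the term $(\Ncal_e-\Ncal_0)(\phi_0-r^{1/2}f)$, both of which have weight $2\delta$.

The operator $F\mapsto(\Ncal_e-\Ncal_0)\theta_F$ has norm $O(\epsilon)$ on admissible pairs. So the equation
\[
F+(\Ncal_e-\Ncal_0)\theta_F=-\Ncal_e\phi_1
\]
has a unique solution $F$, which is $O(\epsilon)$ and Lipschitz in $e$. The function $\phi:=(\phi_1+\theta_F)\circ\Psi^{-1}$ is then harmonic in $\Omega_2$ and satisfies the Neumann condition. Moreover $\nabla\phi-(U_0+U_F)e_3\in L^2$, with $U_0+U_F>0$ for small $\epsilon$. We fix such an $\epsilon$.

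We turn to the pressure condition. For $t\leq-1$ we have $\phi\circ\Psi=r^{1/2}(f+\psi+\tilde\psi)$, where $\tilde\psi$ is bounded in $H^4_{2\delta}$ and Lipschitz in $e$. Using $\Lcal_3(h,\psi)=e$, we can write
\[
r\big(H-|\nabla\phi|^2-b-\gamma x_2\big)\circ\Psi=e+E(e)\qquad\text{for }t\leq-1.
\]
By \eqref{quad} and the inequality $2\delta<1$, the map $E$ is bounded and Lipschitz with values in $H^2_{2\delta,\rm even}(t\leq-1)$.

Multiplication by $\chi_T(t):=\chi(t+T)$ maps $H^2_{2\delta}$ to $H^2_\delta$ with norm at most $C\exp(-\delta T)$. For large $T$, the map $e\mapsto-\chi_TE(e)$ is therefore a contraction of the ball. At its fixed point, $e+E(e)=0$ for $t\leq-T-1$. Thus all the equations of Problem~\ref{P.pot} hold near the origin.

To check smoothness, write the fixed point equation as
\[
(1-\chi_T)\,\Lcal_3(h,\psi)+\chi_T\,r\big(H-|\nabla\phi|^2-b-\gamma x_2\big)\circ\Psi=0 .
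\]
This is a quasilinear elliptic equation of second order for $h$, which involves $\psi$ and $\phi\circ\Psi$ only up to their first derivatives. These two functions solve Neumann problems, and so they are locally of class $C^{k,1/2}$ whenever $h$ is. Starting from $h\in H^4_{\rm loc}\subset C^{2,1/2}_{\rm loc}$, Schauder estimates show that everything is smooth away from the origin.

The function $\sigma(H-|\nabla\phi|^2-b-\gamma x_2)$ on $\Scal=\pa\Omega_2$ is then smooth and vanishes near the origin. We let $p_{\rm ext}$ be any extension of it in $C_c^\infty(\R^3\setminus\{0\})$. The first assertion of the theorem holds with $U=\sqrt{2\sigma/\rho_2}\,(U_0+U_F)$.

Finally, by the Sobolev embedding, $h$, $\psi$ and $\tilde\psi$ are $O(r^\delta)$ as $r\to0$, together with their derivatives up to second order in $(t,y)$. Hence $D\Psi=I+O(r^\delta)$, and the bounds \eqref{rates} near the origin follow from those for the cone.
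\end{proof}

\end{document}
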